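\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\SL}{SL}

\title{Odd and Even Values of the Partition Function\\ Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p(n)$ be the number of partitions of $n$. We prove that, for every
$\epsilon>0$ and all large $x$, each parity is taken by $p(n)$ for at least
$x^{3/4}/(\log x)^{1+\epsilon}$ integers $n\le x$.

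The proof rests on a family of congruences modulo $2$, indexed by pairs of primes.
Each one relates about $x^{1/4}$ values of $p$ at arguments up to $x$, where Euler's
recurrence needs about $x^{1/2}$. We also obtain the exponent $3/4$ for the odd
coefficients of any integral weakly holomorphic modular form of level one which has
a pole modulo $2$.
\end{abstract}

Let $p(n)$ be the \emph{partition function}, defined by
$\sum_{n\ge0}p(n)q^n=\prod_{m\ge1}(1-q^m)^{-1}$. For $\delta\in\{0,1\}$, let
\[
 P_\delta(x)\ :=\ \#\{\,n\le x\ ;\ p(n)\equiv\delta \pmod 2\,\}.
\]
Parkin and Shanks \cite{PS} conjectured that $P_0(x)\sim P_1(x)\sim x/2$. The
\emph{square-root barrier} is the problem of proving the much weaker bound
$P_\delta(x)\ge x^{1/2+\theta}$, for some $\theta>0$ and all large $x$.

Both parities occur infinitely often \cite{Kolberg}, and they do so in every
arithmetic progression \cite{Ono,Radu}. Nicolas, Ruzsa and S\'ark\"ozy \cite{NRS}
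proved that $P_\delta(x)\ge x^{1/2-o(1)}$. Refinements by Serre (in the appendix to
\cite{NRS}), Ahlgren \cite{Ahlgren} and others led to the bound
$P_0(x)\gg\sqrt{x}\log\log x$ of Bella\"iche and Nicolas \cite{BN}, and the bound
$P_1(x)\gg\sqrt{x}/\log\log x$ of Bella\"iche, Green and Soundararajan \cite{BGS}.
The common idea is to multiply the generating function by a theta series, or by one
of its Frobenius powers, and to study the product. This gives linear relations with
roughly $\sqrt{x}$ terms, and every published lower bound known to us has the form
$x^{1/2+o(1)}$.

We break the barrier for both parities. Our main result
(Theorem \ref{thm:main}) is that
\[
 P_0(x),\ P_1(x)\ \ \ge\ \ \frac{x^{3/4}}{(\log x)^{1+\epsilon}}
 \qquad\text{for every $\epsilon>0$ and all $x\ge x_0(\epsilon)$.}
\]
We also multiply by a Frobenius power of a theta series, but we apply it to the
product of \emph{two} Hecke images of the generating function. The resulting
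relations have only about $x^{1/4}$ terms. The method does not give positive
density, and the Parkin--Shanks conjecture remains out of its reach.

In \S\ref{S:hecke}, we write these Hecke images as polynomials in the generating
function, and find their lowest terms. In \S\ref{S:cong}, we deduce the short
congruences. In \S\ref{S:count}, we count them to obtain the exponent $3/4$, and in
\S\ref{S:log} we use a sieve to improve the logarithmic factor. Lastly,
\S\ref{S:level} treats arbitrary weakly holomorphic forms of level one, including
Klein's $j$-function.

\subsubsection*{Preliminaries \& Notation:}

The letters $a,b,\ell$ denote odd primes. A sum over ``$k$ odd'' runs over the
positive odd integers. We set $p(n):=0$ for $n<0$.

\paragraph{Laurent series:}
If $g=\sum_n\gamma(n)q^n\in\F_2((q))$, then $[q^n]g:=\gamma(n)$, and
$\CT(g):=\gamma(0)$ is the \emph{constant term}. The \emph{support} of $g$ is
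$\{n\,;\,\gamma(n)\ne0\}$. We often use the Frobenius identity
$g^{2^v}=g(q^{2^v})$.

\paragraph{Hecke operators:}
We define
\[
 U_\ell\, g\ :=\ \sum_n\gamma(\ell n)q^n
 \qquad\text{and}\qquad
 T_\ell\, g\ :=\ g(q^\ell)+U_\ell\, g .
\]
It is immediate that $\CT(T_\ell g\cdot h)=\CT(g\cdot T_\ell h)$ for all
$g,h\in\F_2((q))$.

\paragraph{Theta series:}
In $\F_2[[q]]$, let $E:=q\prod_{m\ge1}(1-q^{24m})$ and
$\Delta:=q\prod_{m\ge1}(1-q^m)^{24}$. The identities of Euler and Jacobi give
\begin{equation}\label{eq:theta}
 E=\sum_{k\ge1,\ (k,6)=1}q^{k^2},\qquad
 \Delta=\sum_{k\text{ odd}}q^{k^2},\qquad
 E^3=\Delta(q^3).
\end{equation}
In particular, $E^{12}=\Delta(q^{12})$.

\paragraph{The partition series:}
Let $F:=1/E=\sum_r c(r)q^r$. Thus $c(24n-1)$ is $p(n)$ modulo $2$, and $c(r)=0$ if
$r\not\equiv-1\pmod{24}$.

\section{Hecke Images of the Partition Series}\label{S:hecke}

This section establishes:

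\begin{prop}\label{prop:lowest}
Let $a\equiv5$ and $b\equiv7\pmod{24}$ be primes. Then
\[
 T_aF\ \in\ F^5+F^6\,\F_2[F]
 \qquad\text{and}\qquad
 T_bF\ \in\ F^7+F^8\,\F_2[F].
\]
\end{prop}

We first note that constant terms detect the coefficients of a polynomial in $F$
or $\Delta$.

\begin{lemma}\label{lem:ct}
Let $0\ne Y\in\F_2((q))$ be supported on odd integers, and let $0\ne i\in\Z$. Then
every integer in the support of $Y^i$ has the same $2$-adic valuation as $i$. In
particular, $\CT(Y^i)=0$.
\end{lemma}

\begin{proof}
Write $i=2^vi_0$, with $i_0$ odd. Since $Y$ lies in $q\,\F_2((q^2))$, so does
$Y^{i_0}$. Now use $Y^i=Y^{i_0}(q^{2^v})$.
\end{proof}

The next lemma is a reduction modulo $2$ of Weber's classical modular equations for
$j^{1/3}$. (For the corresponding statement about $j$, see \cite{AKN}.) We include
a proof.

\begin{lemma}\label{lem:poly}
If $\ell\ge5$ is prime, then $T_\ell F\in\F_2[F]$.
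\end{lemma}

\begin{proof}
Let $\Gamma:=\SL_2(\Z)$, and let $w:=E_4/\eta^8$, where $E_4$ is the normalized
Eisenstein series of weight $4$. Thus $w^3=j$. We use the following standard facts
(see \cite[\S12]{Cox}). The function $w$ is holomorphic on the upper half-plane. Its
zeros are simple, and form the $\Gamma$-orbit of $e^{2\pi i/3}$. Also,
$w(Vz)=\chi(V)w(z)$ for $V\in\Gamma$, where $\chi$ is a character of order $3$ which
factors through $\SL_2(\F_3)$.

Let $\sigma:=\left(\begin{smallmatrix}1&0\\0&\ell\end{smallmatrix}\right)$. If $M$
is an integer matrix of determinant $\ell$, then $M\sigma^{-1}$ reduces to an
element of $\SL_2(\F_3)$, and $\chi(M\sigma^{-1})^{-1}w(Mz)$ depends only on the
coset $\Gamma M$. Summing over these cosets, define
\[
 H(z)\ :=\ \sum_{\Gamma M}\chi(M\sigma^{-1})^{-1}w(Mz)
 \ \underset{(*)}{=}\ w(\ell z)+\sum_{s=0}^{\ell-1}w\Big(\frac{z+3s}{\ell}\Big).
\]
For $(*)$, use the representatives
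$\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&3s\\0&\ell\end{smallmatrix}\right)$. They are all
congruent to $\pm\sigma$ modulo $3$, and $\chi(-1)=1$.

Replacing $M$ by $MV^{-1}$ shows that $H(Vz)=\chi(\sigma V\sigma^{-1})H(z)$ for
$V\in\Gamma$. The characters $V\mapsto\chi(\sigma V\sigma^{-1})$ and $\chi^\ell$
agree on $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, whose
conjugates generate $\SL_2(\F_3)$. Hence they are equal.

Choose $e\in\{1,2\}$ with $e\equiv\ell\pmod3$. Then $H/w^e$ is $\Gamma$-invariant
and meromorphic at the cusp. On the upper half-plane, its poles have order at most
$2$ and lie in the orbit of $e^{2\pi i/3}$. But an invariant function has order
divisible by $3$ at those points. Thus $H/w^e$ has no such poles, and is a
polynomial in $j$. It follows that $H\in\mathbb{C}[w]$.

Put $q=e^{2\pi iz}$, and write
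$G(q):=w(3z)=\sum_r\tilde c(r)q^r\in q^{-1}+\Z[[q]]$. We have shown that
\[
 H(3z)\ =\ G(q^\ell)+\ell\sum_n\tilde c(\ell n)q^n
\]
is a polynomial in $G$. By successively removing leading terms, we see that this
polynomial has integer coefficients. Finally, $E_4\equiv1\pmod 2$, so
$G\equiv q^{-1}\prod_m(1-q^{3m})^{-8}\equiv F$. The lemma follows on reducing
modulo $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lowest}]
For $\ell\ge5$, write $T_\ell F=\sum_{i\ge0}e_i(\ell)F^i$. The support of $F^i$ lies
in the class $-i$ modulo $24$. The support of $T_\ell F$ lies in the class $-\ell$,
because $\ell^2\equiv1\pmod{24}$. Since the powers of $F$ are linearly independent,
$e_i(\ell)=0$ unless $i\equiv\ell\pmod{24}$. It remains to prove that
$e_5(a)=e_7(b)=1$.

For $i\ge1$, we have
\[
 e_i(\ell)\ \underset{(*)}{=}\ \CT(T_\ell F\cdot E^i)
 \ \underset{(\dagger)}{=}\ [q^\ell]E^i .
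\]
Here $(*)$ is Lemma \ref{lem:ct}, and $(\dagger)$ holds since
$T_\ell F=q^{-\ell}+O(q)$ and $E^i=O(q)$.

We have $E^5=E(q)E(q^4)$. By (\ref{eq:theta}), $e_5(a)$ is therefore the parity of
the number of solutions of $a=u^2+4v^2$ in positive integers prime to $6$. By
Fermat's theorem, this equation has exactly one solution in positive integers. Both
$u$ and $v$ are odd because $a\equiv5\pmod8$, and neither is divisible by $3$
because $a\equiv2\pmod3$. Thus $e_5(a)=1$.

Likewise, $E^7=E(q^4)\Delta(q^3)$. So $e_7(b)$ is the parity of the number of
positive solutions of $b=4u^2+3v^2$ with $(u,6)=1$ and $v$ odd. As
$b\equiv1\pmod3$, there is exactly one representation $b=y^2+3v^2$ in positive
integers, and $3\nmid y$. As $b\equiv7\pmod8$, it has $v$ odd and
$y\equiv2\pmod4$. Thus $e_7(b)=1$.
\end{proof}

\section{A Short Congruence}\label{S:cong}

We now turn Proposition \ref{prop:lowest} into a relation between values of $p$.

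\begin{thm}\label{thm:cong}
Let $a\equiv5$ and $b\equiv7\pmod{24}$ be primes with $1/23<a/b<23$. Then
\[
 S(a,b)\ :=\ \sum_{k\text{ odd}}\left[\,
 p\Big(\frac{a(b-12k^2)+1}{24}\Big)+p\Big(\frac{b(a-12k^2)+1}{24}\Big)\right]
\]
is even if $(a+b)/12$ is a square, and odd otherwise.
\end{thm}

\begin{example}
We have
\[
\begin{array}{rclcl}
 S(29,31)&=&p(23)+p(22)&=&1255+1002,\\
 S(53,31)&=&p(42)+p(53)&=&53174+329931,\\
 S(29,79)&=&p(81)+p(56)&=&18004327+526823.
\end{array}
\]
The first two are odd. The third is even, and indeed $29+79=12\cdot3^2$.
\end{example}

We will compute one constant term in two ways. The following expansion is stated in
the generality needed for \S\ref{S:level}.

\begin{lemma}\label{lem:expand}
Let $g=\sum_{n\ge-M}\gamma(n)q^n\in\F_2((q))$ be supported on odd integers. Let
$a,b>M$ be odd primes, and let $J\ge1$. Then
\begin{multline*}
 \CT\big(T_ag\cdot T_bg\cdot\Delta(q^J)\big)\ =\
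 \CT\big(g(q^a)\,g(q^b)\,\Delta(q^J)\big)\\
 +\ \sum_{m=1}^M\gamma(-m)\sum_{k\text{ odd}}
 \Big[\gamma\big(a(bm-Jk^2)\big)+\gamma\big(b(am-Jk^2)\big)\Big].
\end{multline*}
Inside the square brackets, only positive arguments contribute.
\end{lemma}

\begin{proof}
Since $a,b>M$ and $\gamma(0)=0$, the series $U_ag$ and $U_bg$ are supported on
positive integers. So is $\Delta(q^J)$. Expand $T_ag\cdot T_bg$ into four products.
The product $U_ag\cdot U_bg$ contributes nothing, and $g(q^a)g(q^b)$ gives the first
term. In $U_ag\cdot g(q^b)\cdot\Delta(q^J)$, a constant arises from monomials
$\gamma(an)q^n$, $\gamma(-m)q^{-bm}$ and $q^{Jk^2}$ with $n=bm-Jk^2>0$, which forces
$m\ge1$. The fourth product is symmetric to this one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
Recall that $\Delta(q^{12})=F^{-12}$. By Proposition \ref{prop:lowest}, the series
$T_aF\cdot T_bF\cdot\Delta(q^{12})$ lies in $1+F\,\F_2[F]$. Hence, in $\F_2$,
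\[
 1\ \underset{(*)}{=}\ \CT\big(T_aF\cdot T_bF\cdot\Delta(q^{12})\big)
 \ \underset{(\dagger)}{=}\ \CT\big(F(q^a)F(q^b)\Delta(q^{12})\big)+S(a,b),
\]
where $(*)$ is Lemma \ref{lem:ct}, and $(\dagger)$ is Lemma \ref{lem:expand} with
$M=1$.

Now $F=q^{-1}+O(q^{23})$, so the hypothesis on $a/b$ gives
$F(q^a)F(q^b)=q^{-a-b}+O(q)$. The last constant term is therefore
$[q^{a+b}]\Delta(q^{12})$. This equals $1$ exactly when the odd integer $(a+b)/12$
is a square.
\end{proof}

\section{Odd and Even Values}\label{S:count}

An odd sum has an odd term. If it has an even number of terms, then it has an even
term as well. We apply this to the sums $S(a,b)$ to get:

\begin{thm}\label{thm:basic}
For $\delta\in\{0,1\}$ and all large $x$, we have
$P_\delta(x)\gg x^{3/4}/(\log x)^2$.
\end{thm}

For a prime $\ell$, let
\[
 \lambda(\ell)\ :=\ \#\{k\text{ odd}\ ;\ 12k^2<\ell\}
 \ =\ \Big\lfloor\sqrt{\ell/48}+\tfrac12\Big\rfloor .
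\]
Let $N$ be large. Call a pair of primes $(a,b)$ \emph{admissible} if:
\begin{enumerate}
\item[(i)] $a,b\in(N/2,N]$, with $a\equiv5$ and $b\equiv7\pmod{24}$;
\item[(ii)] $\lambda(a)$ and $\lambda(b)$ are even;
\item[(iii)] $(a+b)/12$ is not a square.
\end{enumerate}

\begin{lemma}\label{lem:many}
There are $\gg N^2/(\log N)^2$ admissible pairs.
\end{lemma}

\begin{proof}
We use the following form of a theorem of Vinogradov (see \cite{BKMST}): if
$\alpha\neq0$ and $\beta$ are real, then $\alpha\sqrt\ell+\beta\ell$ is uniformly
distributed modulo $1$ as $\ell$ runs over the primes. Take $\beta\in\frac1{24}\Z$,
and apply Weyl's criterion and the prime number theorem for progressions. It follows
that $\sqrt{\ell/192}$ is uniformly distributed modulo $1$ along the primes in each
reduced class modulo $24$.

Now $\lambda(\ell)$ is even exactly when the fractional part of
$\sqrt{\ell/192}+\frac14$ is less than $\frac12$. So (i) and (ii) leave
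$(1+o(1))N/(32\log N)$ choices for each of $a$ and $b$. Condition (iii) removes only
$O(N^{3/2})$ pairs.
\end{proof}

Let $\cR(a,b)$ be the set of positive integers of the form $a(b-12k^2)$ or
$b(a-12k^2)$, with $k$ odd. If $(a,b)$ is admissible, then every element of
$\cR(a,b)$ is less than $N^2$, and is congruent to $-1$ modulo $24$.

\begin{lemma}\label{lem:both}
If $(a,b)$ is admissible, then $c$ takes both values $0$ and $1$ on $\cR(a,b)$.
\end{lemma}

\begin{proof}
Discard the terms of $S(a,b)$ with negative argument. Modulo $2$, what remains is a
sum of $\lambda(a)+\lambda(b)$ terms $c(r)$, each with $r\in\cR(a,b)$. The sum is
$1$ by Theorem \ref{thm:cong}, so the terms are not all $0$. Their number is even,
so they are not all $1$.
\end{proof}

For $1\le n\le N$, let $\nu(n)$ be the number of $k\ge1$ such that $n+12k^2$ is a
prime in $(N/2,N]$. Clearly $\nu(n)\le\sqrt N$.

\begin{lemma}\label{lem:count}
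Let $x$ be large and $N:=\sqrt{24x-1}$. Let $K>0$, and let $\mathcal{A}$ be a set of
admissible pairs such that $\nu(\ell-12k^2)\le K$ whenever $\ell$ belongs to a pair
in $\mathcal{A}$, $k$ is odd, and $12k^2<\ell$. Then
$P_\delta(x)\ge\#\mathcal{A}/(2K)$ for $\delta\in\{0,1\}$.
\end{lemma}

\begin{proof}
For each $(a,b)\in\mathcal{A}$, use Lemma \ref{lem:both} to choose $r\in\cR(a,b)$
with $c(r)=\delta$. Then $(r+1)/24$ is counted by $P_\delta(x)$. It suffices to show
that any given $r$ is chosen at most $2K$ times.

If $r$ is chosen for a pair, then one prime $\ell$ of the pair divides $r$, and the
other has the form $r/\ell+12k^2$. Since $r<N^2<(N/2)^3$, there are at most two
possibilities for $\ell$. For each one that occurs, there are at most
$\nu(r/\ell)\le K$ possibilities for the other prime. The residues modulo $24$ then
determine the order of the pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basic}]
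Apply Lemma \ref{lem:count} to the set of all admissible pairs, with $K=\sqrt N$,
and use Lemma \ref{lem:many}.
\end{proof}

\section{Saving a Logarithm}\label{S:log}

The bound $\nu(n)\le\sqrt N$ makes no use of primality. Taking it into account gives
the main result.

\begin{thm}\label{thm:main}
Let $\epsilon>0$ and $\delta\in\{0,1\}$. For all sufficiently large $x$,
\[
 P_\delta(x)\ \ge\ \frac{x^{3/4}}{(\log x)^{1+\epsilon}} .
\]
\end{thm}

Fix $0<\epsilon<1$, and let $N$ be large in terms of $\epsilon$. For $1\le n\le N$,
let $\chi_n$ be the primitive quadratic character attached to $\Q(\sqrt{-3n})$. Its
conductor is at most $12N$. Call $n$ \emph{exceptional} if
$L(1,\chi_n)<(\log N)^{-\epsilon}$.

\begin{lemma}\label{lem:sieve}
If $n$ is not exceptional, then $\nu(n)\ll\sqrt N/(\log N)^{1-2\epsilon}$.
\end{lemma}

\begin{proof}
For $\ell\ge5$, let $\rho(\ell)$ be the number of roots of $12k^2+n$ modulo $\ell$.
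Then $\rho(\ell)=1+\chi_n(\ell)$ if $\ell\nmid n$, and $\rho(\ell)=1$ otherwise.
Thus, with absolute implied constants,
\[
 \nu(n)\ \underset{(*)}{\ll}\ \sqrt N\prod_{5\le\ell\le\sqrt N}
 \Big(1-\frac{\rho(\ell)}{\ell}\Big)
 \ \underset{(\dagger)}{\ll}\ \sqrt N\,\frac{n}{\varphi(n)}
 \prod_{\ell\le N^8}\Big(1-\frac1\ell\Big)\Big(1-\frac{\chi_n(\ell)}{\ell}\Big),
\]
where the last product includes the prime $2$. Here $(*)$ is Brun's upper bound
sieve \cite[Theorem 2.2]{HR}, which is uniform because $\rho(\ell)\le2$, and
$(\dagger)$ uses Mertens' theorem.

Since $1*\chi_n\ge0$, the reciprocal of the last product is at least
\[
 \sum_{N^4<m\le N^8}\frac{(1*\chi_n)(m)}{m}
 \ =\ 4L(1,\chi_n)\log N+O(1/N)\ \gg\ (\log N)^{1-\epsilon}.
\]
The equality follows by partial summation from the elementary estimate
$\sum_{m\le y}(1*\chi_n)(m)=L(1,\chi_n)y+O(N\sqrt y)$. To finish, recall that
$n/\varphi(n)\ll\log\log N$.
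\end{proof}

\begin{lemma}\label{lem:exc}
There are $O(\sqrt N/(\log N)^2)$ exceptional integers $n\le N$.
\end{lemma}

\begin{proof}
Siegel's theorem says that $L(1,\chi)\gg_\epsilon D^{-\epsilon/9}$ for a primitive
quadratic character of conductor $D$. So if $n$ is exceptional, then $\chi_n$ has
conductor greater than $(\log N)^8$.

By \cite[Proposition 2.2]{GS}, all but $O(Q^{1/4})$ primitive characters of
conductor at most $Q$ satisfy $|L(1,\chi)|\gg1/\log\log Q$. Hence, for $Q\le24N$,
only $O(Q^{1/4})$ characters with conductor in $(Q/2,Q]$ arise from exceptional
$n$. Each of them determines the squarefree part of $3n$, which is at least $Q/8$,
and so arises from $O(\sqrt{N/Q})$ values of $n$. Now sum $\sqrt N\,Q^{-1/4}$ over
the powers of two $Q>(\log N)^8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N:=\sqrt{24x-1}$. By Lemma \ref{lem:exc}, only $O(N/(\log N)^2)$ primes up to
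$N$ have the form $n+12k^2$ with $n$ exceptional. These primes belong to
$O(N^2/(\log N)^3)$ admissible pairs. Let $\mathcal{A}$ consist of the remaining
admissible pairs, so that $\#\mathcal{A}\gg N^2/(\log N)^2$ by Lemma
\ref{lem:many}. Lemmas \ref{lem:count} and \ref{lem:sieve} give
$P_\delta(x)\gg N^{3/2}/(\log N)^{1+2\epsilon}$. Since $\epsilon$ is arbitrary, the
theorem follows.
\end{proof}

\section{Weakly Holomorphic Forms of Level One}\label{S:level}

Modulo $2$, we have $j=\Delta^{-1}$. The classical theory of Hecke operators shows
that each $T_\ell$ preserves both $\F_2[\Delta]$ and $\F_2[\Delta^{-1}]$. Thus the
method also applies to Laurent polynomials in $\Delta$, and we will prove:

\begin{thm}\label{thm:level}
Let $\sum_n\gamma(n)q^n\in\Z((q))$ be a weakly holomorphic modular form for
$\SL_2(\Z)$, of any even weight. Suppose $\gamma(n)$ is odd for some $n<0$. Then,
for all large $x$,
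\[
 \#\{1\le n\le x\ ;\ \gamma(n)\text{ is odd}\}\ \gg\ \frac{x^{3/4}}{(\log x)^2},
\]
where the implied constant depends on the form.
\end{thm}

For example, this applies to Klein's $j$-function. In place of the explicit
Proposition \ref{prop:lowest}, we use two known theorems.

For even $J$, let $\cF_J$ be the span of $\Delta,\Delta^3,\dots,\Delta^{J-1}$. It is
stable under every $T_\ell$. Let $\T_J\subset\operatorname{End}(\cF_J)$ be the unital
algebra which they generate, and let $\T:=\varprojlim\T_J$. For odd $n\ge1$, the
usual operator $T_n\in\T$ satisfies $[q]\,T_nh=[q^n]h$.

\begin{description}
\item[(A)] (Nicolas and Serre \cite{NS1,NS2}.) $\T$ is the power series ring
$\F_2[[T_3,T_5]]$. If $\fm$ is its maximal ideal, then $\fm^s\cF_J=0$ for some
$s=O(\sqrt J)$.

\item[(B)] (Bella\"iche \cite{Bel}.) There is a continuous class function $t$, from
the Galois group of the maximal extension of $\Q$ unramified outside $2$ and
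$\infty$ to $\T$, such that $t(\mathrm{Frob}_\ell)=T_\ell$ and
$t(y)t(z)=t(yz)+t(yz^{-1})$.
\end{description}

By Chebotarev's theorem, (B) has two consequences. First, every value of the map
$\ell\mapsto T_\ell\in\T_J$ is attained on a set of primes of positive natural
density. Second, the span of these values is closed under multiplication, and so is
an ideal of $\T_J$.

\begin{prop}\label{prop:general}
Let $g\in\F_2((q))$ be a finite sum of odd powers of $\Delta$, and suppose $g$ has a
pole. Then there are a power of two $J$, and sets of primes $\mathcal{P}$ and
$\mathcal{P}'$ of positive natural density, such that
\[
 \CT\big(T_ag\cdot T_bg\cdot\Delta(q^J)\big)=1
 \qquad\text{for all $a\in\mathcal{P}$ and $b\in\mathcal{P}'$.}
\]
\end{prop}

\begin{proof}
Write $g=g^-+g^+$, separating the negative and positive powers of $\Delta$. Choose
an even $D$ with $g^+\in\cF_D$. Since $T_\ell g$ is supported on odd integers, Lemma
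\ref{lem:ct} allows us to write
\[
 T_\ell g\ =\ \sum_{i>-D,\ 2\nmid i}v_\ell(i)\,\Delta^{-i}.
\]
Let $J$ be a large power of two. Let $X$ be the space of $\F_2$-valued functions on
the odd integers in $(-D,J+D)$, and regard each $v_\ell$ as an element of $X$ by
restriction. Then $\dim X=J/2+D$, and the bilinear form
$\langle v,v'\rangle:=\sum_iv(i)v'(J-i)$ on $X$ is nondegenerate. Since
$\Delta(q^J)=\Delta^J$, Lemma \ref{lem:ct} gives
\begin{equation}\label{eq:pairing}
 \CT\big(T_ag\cdot T_bg\cdot\Delta(q^J)\big)\ =\ \langle v_a,v_b\rangle .
\end{equation}

\begin{claim}\label{cl:frob}
The vector $v_\ell\in X$ depends only on the image of $T_\ell$ in $\T_{J+D}$.
\end{claim}

\noindent\emph{Proof.}
If $i>0$, then $v_\ell(i)=\CT(T_\ell g\cdot\Delta^i)=\CT(g\cdot T_\ell\Delta^i)$. If
$i<0$, then $v_\ell(i)$ is the coefficient of $\Delta^{-i}$ in $T_\ell g^+$.
\hfill$\Diamond$

\begin{claim}\label{cl:dim}
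The vectors $v_\ell$ span a subspace $V\subset X$ with
$\dim V\ge J/2-O_g(\sqrt J)$.
\end{claim}

\noindent\emph{Proof.}
Let $W$ be the space of all $h\in\cF_J$ such that $\CT(T_\ell g\cdot h)=0$ for every
$\ell$. Looking only at the coordinates $0<i<J$, we get $\dim V\ge J/2-\dim W$.

Let $\tau:=\sum_{m\text{ odd}}([q^{-m}]g)\,T_m\in\T$, so that
$\CT(gh)=[q]\,\tau h$ for all $h\in\bigcup_J\cF_J$. If $g$ has a pole of order $M$,
then $\CT(g\Delta^M)=1$. Hence $\tau\ne0$.

Suppose $h\in W$. Then $[q]\,\tau T_\ell h=0$ for all $\ell$. The $T_\ell$ span an
ideal of $\T_J$, so $[q]\,\tau T_nT_3h=0$ for all odd $n\ge1$. This says that every
coefficient of $\tau T_3h$ vanishes. Therefore the injective map
$h\mapsto(T\mapsto[q]\,Th)$ sends $W$ into the dual of $\T/(\tau T_3,\fm^s)$, with
$s$ as in (A).

By (A), $\tau T_3$ is a nonzero power series in two variables. Let $e$ be its order,
which depends only on $g$. Then each of the $s$ graded pieces of
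$\T/(\tau T_3,\fm^s)$ has dimension at most $e$. Thus
$\dim W\le es=O_g(\sqrt J)$. \hfill$\Diamond$

\medskip
For large $J$, Claim \ref{cl:dim} gives $\dim V>\frac12\dim X$, so the form cannot
vanish identically on $V\times V$. Hence $\langle v_{a_0},v_{b_0}\rangle=1$ for some
odd primes $a_0$ and $b_0$. Let $\mathcal{P}$ be the set of primes $a$ with
$T_a=T_{a_0}$ in $\T_{J+D}$, and define $\mathcal{P}'$ from $b_0$ in the same way.
Both sets have positive density. Claim \ref{cl:frob} and equation
(\ref{eq:pairing}) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
An integral weakly holomorphic form is an integer polynomial in the Eisenstein
series $E_4,E_6$, the discriminant, and its inverse. Its reduction modulo $2$
therefore lies in $\F_2[\Delta,\Delta^{-1}]$. Write this reduction as a constant plus
$\sum_{v\ge0}g_v(q^{2^v})$, where each $g_v$ is a sum of odd powers of $\Delta$. By
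Lemma \ref{lem:ct}, the summands have disjoint supports. At least one $g_v$ has a
pole, and it suffices to prove the bound for that series. So let $g:=g_v$, and
rename its coefficients so that $g=\sum_{n\ge-M}\gamma(n)q^n$.

Take $J,\mathcal{P},\mathcal{P}'$ from Proposition \ref{prop:general}, and let
$N:=\sqrt{x/M}$. There are $\gg N^2/(\log N)^2$ pairs
$(a,b)\in\mathcal{P}\times\mathcal{P}'$ with $a,b\in(N/2,N]$.

If $\CT(g(q^a)g(q^b)\Delta(q^J))\ne0$, then $ar+br'+Jk^2=0$ for some odd
$r,r'\ge-M$ and some $k\ge1$. This forces $r,r'<2M$ and $k\ll\sqrt N$. Since
$r,r',a,k$ determine $b$, it happens for only $O(N^{3/2})$ pairs.

For each of the other pairs, Lemma \ref{lem:expand} provides an integer
$n\in[1,x]$ with $\gamma(n)=1$, of the form $a(bm-Jk^2)$ or $b(am-Jk^2)$, where
$1\le m\le M$. A given $n$ has at most two prime factors in $(N/2,N]$. Once such a
factor is chosen, $m$ and $k$ determine the other prime of the pair. Thus each $n$
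arises from $O(\sqrt N)$ pairs, and we obtain $\gg N^{3/2}/(\log N)^2$ distinct
values of $n$.
\end{proof}

\end{document}
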